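\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\s}{\mathbb S}
\newcommand{\WW}{\mathbb W}
\newcommand{\W}{\mathsf W}
\newcommand{\T}{\mathbf{\Theta}}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Hs}{\mathcal H}
\newcommand{\tG}{\widetilde G}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
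\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Olshanski's conjecture via $C^*$-correspondences]{Olshanski's conjecture for noncompact pairs\\ via $C^*$-correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the admissible unitary representations of the ten infinite-dimensional classical pairs $(G,K)$ of noncompact type and infinite rank. All of them arise from the oscillator representation, as Olshanski conjectured. This was known for the three complex groups. The classification is an equivalence of categories, given by Rieffel induction along a bimodule whose inner product is Li's integral of matrix coefficients. It also covers products of these groups and subgroups much smaller than $K$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

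Let $G=\bigcup G(n)$ be the limit of a series of noncompact classical groups whose real rank tends to infinity, such as $GL(n,\R)$ or $Sp(2n,\R)$. Let $K=\bigcup K(n)$ be the limit of their maximal compact subgroups. There are ten such pairs $(G,K)$, listed in Table~\ref{table}. The group $G$ has too many unitary representations for a classification to be possible, and Olshanski \cite{Ol} singled out a tractable class. Write $K_n$ for the subgroup of $K$ that fixes the first $n$ coordinates. A unitary representation of $G$ is \emph{admissible} if the vectors fixed by some $K_n$ are dense. Olshanski constructed irreducible admissible representations by restricting oscillator representations to $G$ and decomposing them under compact dual groups. He conjectured that there are no others.

Olshanski proved the corresponding statement for the pairs of finite rank, such as $G=SO_0(p,\infty)$. In infinite rank, the representations with a $K$-fixed vector were classified by Nessonov \cite{Ne86} for $GL(\infty,\C)$, and Pickrell \cite{Pi} determined the form of the spherical functions in general. Nessonov \cite{Ne01} later classified all admissible representations of the three complex groups. We know of no earlier proof of the conjecture for the seven real groups.

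For a single group $G(n)$ there is a theorem of the same shape. Howe \cite{Ho82} attached a rank to its unitary representations, and Li \cite{Li1,Li2} showed that those of low rank are theta lifts from a smaller group $H$. Li constructs the lift by integrating matrix coefficients over $H$. Goffeng, Mesland and \c{S}eng\"un \cite{GMS} (see also \cite{Se}) observed that these matrix coefficients form a $C^*(H)$-valued inner product, so that Li's construction is an instance of Rieffel induction. In this paper we carry their observation over to $G$ and use it to prove Olshanski's conjecture for all ten pairs.

\subsection{A blueprint}
Let $V$ be a finite-dimensional space with a form of the type dual to $G$, and let $H$ be its isometry group. The dual pair $(G(n),H)$ is in the stable range for all large $n$. Still, the recipe of \cite{GMS} does not apply to $G$ as it stands. An oscillator representation of $G$ is an infinite tensor product $\F_J$ that depends on a complex structure $J$, and an element $h\in H$ maps $\F_J$ to $\F_{hJ}$. Only the compact stabilizer $H_J$ acts on $\F_J$.

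We therefore use all complex structures at once. They form a space $\X_V$ on which $H$ acts properly. For two compactly supported sections $\xi,\eta$ of the family $(\F_J)$, the matrix coefficient
\begin{equation}\label{coefficient}
\langle \xi,\eta\rangle_A(h,J):=\big\langle \xi(J),\,h\,\eta(h^{-1}J)\big\rangle
\end{equation}
is a function on $H\times\X_V$. It has the two properties needed for Rieffel induction:
\begin{itemize}
\item[(A1)] $\langle\xi,\eta\rangle_A$ belongs to the crossed product $A_V:=C_0(\X_V)\rtimes H$,
\item[(A2)] $\langle\xi,\xi\rangle_A\geq0$ in $A_V$.
\end{itemize}
This gives a Hilbert $A_V$-module $\T_V$ with an action of $G$, and hence an induction functor $\Ind_V$. On the $K_n$-fixed vectors it is Li's lift from $H$ to $G(n)$.

It matters that $\Ind_V$ is defined on all representations of $A_V$, and not just on irreducible ones. We show that the functor is fully faithful, so its image is closed under passing to subrepresentations. It is then enough to embed a given admissible representation in some induced representation, however large.

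\subsection{Main results}
The oscillator representation is in general only projective, so one has to allow coverings. We work with the limit $\tG$ of the universal covers of the derived groups, and we replace $K$ by its semisimple part. Proposition~\ref{fullgroup} passes back to $G$. The following is a case of Theorem~\ref{main}.

\begin{maintheorem}\label{thm1}
Let $(G,K)$ be one of the ten pairs. Rieffel induction along $\bigoplus_V\T_V$ is an equivalence from the category of representations of the $C^*$-algebra $\bigoplus_V C_0(\X_V)\rtimes H_V$ to the category of admissible representations of $\tG$. Here $V$ runs over isometry classes.
\end{maintheorem}

The irreducible representations of these crossed products are known, and we obtain Olshanski's conjecture. See Corollary~\ref{irreducibles}.

\begin{maincorollary}\label{cor2}
The irreducible admissible representations of $\tG$ are the multiplicity spaces
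\[
T_{V,J,\lambda}=\Hom_{H_J}(\lambda,\F_J),\qquad J\in\X_V,\quad \lambda\in\widehat{H_J}.
\]
Two of them are equivalent if and only if their data are isomorphic. Every admissible representation is of type~I.
\end{maincorollary}

The proof needs only a small part of $K$. Both statements remain true when $G$ is a finite product of the ten groups and $K$ is replaced by a limit of compact semisimple groups that contains a diagonal copy of $SO(\infty)$. Examples are $(Sp(2\infty,\R),SO(\infty))$ and $(GL(\infty,\R)^m,SO(\infty))$. Pairs of this kind were studied by Neretin \cite{Ner}, and we work in this generality throughout. Olshanski also stated his conjecture for pairs of compact type, such as $(U(\infty),O(\infty))$. We do not treat those.

For the ten pairs, the construction of $T_{V,J,\lambda}$, its irreducibility and the inequivalence statement are due to Olshanski. We reprove them along the way. What is new is exhaustion and the equivalence of categories. The use of Heisenberg subgroups in Proposition~\ref{weyl} comes from the work of Howe and Li, and a notion of rank is also central in \cite{Ne01}. Lemma~\ref{shift} belongs to Olshanski's semigroup method.

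\subsection{Structure of the paper}
Section~\ref{background} collects what we need about $C^*$-algebras. Section~\ref{groups} introduces the groups and their oscillator representations. The bimodule is constructed in Section~\ref{bimodule}. In Section~\ref{commutant} we prove that induction is fully faithful, and in Section~\ref{exhaustion} that it reaches every admissible representation. Section~\ref{irred} describes the irreducible representations.

\section{Background on $C^*$-algebras}\label{background}

All Hilbert spaces are separable, and inner products are linear in the second variable. Representations of $C^*$-algebras are nondegenerate, and morphisms are bounded intertwiners.

\subsection{Rieffel induction}
Let $\s$ be a right module over a dense $*$-subalgebra of a $C^*$-algebra $A$. Suppose that $\s$ has a Hermitian form with values in that subalgebra, compatible with the module structure, such that $\langle\xi,\xi\rangle_A\ge0$ in $A$. Then its separated completion $\T$ is a Hilbert $A$-module \cite[Lemma 2.16]{RW}.

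For a representation $\M$ of $A$, the Hilbert space $\T\otimes_A\M$ is the separated completion of $\s\otimes\M$ for the form
\[
\langle \xi\otimes u,\eta\otimes v\rangle=\langle u,\langle\xi,\eta\rangle_A\,v\rangle .
\]
If a topological group acts strongly continuously on $\T$ by unitary module operators, then it acts unitarily on $\T\otimes_A\M$. The resulting functor, \emph{Rieffel induction} \cite{Ri74}, respects adjoints and direct sums. The group need not be locally compact.

\subsection{Proper actions}\label{proper}
Let a unimodular Lie group $H$ act properly on a second countable locally compact space $\X$, and put $(hf)(J)=f(h^{-1}J)$. A representation of $A=C_0(\X)\rtimes H$ is a Hilbert space with compatible actions of $C_0(\X)$ and $H$. We use three standard facts; see \cite{Wi} for crossed products.

First, there is a \emph{cut-off function}. This is a continuous $\chi\geq0$ on $\X$ with $\int_H(h\chi)^2\,dh=1$, whose support meets $HC$ in a compact set for every compact $C\subset\X$.

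Second, a representation $\M$ of $C_0(\X)$ gives a \emph{regular representation} of $A$ on $R(\M)=L^2(H,\M)$, with
\[
(ku)(h)=u(k^{-1}h),\qquad (fu)(h)=(h^{-1}f)\,u(h).
\]

Third, $A$ is of type I, and its irreducible representations are given by Mackey's imprimitivity theorem. Let $\C_J$ be evaluation at $J\in\X$. The compact stabilizer $H_J$ acts on $R(\C_J)=L^2(H)$ by right translation, and this action commutes with $A$. The irreducible representations of $A$ are
\begin{equation}\label{mackey}
\M_{J,\lambda}=\Hom_{H_J}(\lambda,R(\C_J)),\qquad \lambda\in\widehat{H_J}.
\end{equation}
Two of them are equivalent exactly when the pairs $(J,\lambda)$ are conjugate under $H$.

\subsection{Two theorems of de Finetti type}
The first theorem is due to Freedman for scalar sequences. The version for vectors is in \cite{Da}. It extends from $\R^k$ to $\R^\N$ by taking finitely many coordinates at a time.

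\begin{theorem}\label{freedman}
Let $y_1,y_2,\dots$ be random vectors in $\R^\N$. Suppose that for every $m$ the law of $(y_1,\dots,y_m)$ is invariant under $O(m)$ acting on the index. Then $C=\lim_N\frac1N\sum_{i\le N}y_iy_i^t$ exists entrywise almost surely. Given $C$, the $y_i$ are independent centred Gaussian vectors with covariance $C$.
\end{theorem}

The second is the locally normal form of St\o rmer's theorem on symmetric states.

\begin{theorem}[Hudson--Moody \cite{HM}]\label{definetti}
For each $m\geq1$, let $\gamma_m$ be a density operator on $\mathcal K^{\otimes m}$ that commutes with permutations of the factors. Suppose that $\gamma_m$ is the partial trace of $\gamma_{m+1}$. Then there is a probability measure $\mu$ on the density operators of $\mathcal K$ such that $\gamma_m=\int\rho^{\otimes m}\,d\mu(\rho)$ for all $m$.
\end{theorem}

\section{Infinite classical groups}\label{groups}

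\subsection{The groups}
Let $D$ be a real algebra with an involution $*$ and a sign $\varepsilon$, as in Table~\ref{table}. In the last three rows the involution exchanges the two factors. Put
\[
G(n)=\Big\{g\in GL_{2n}(D):\ g\begin{pmatrix}0&1\\-\varepsilon&0\end{pmatrix}g^*=\begin{pmatrix}0&1\\-\varepsilon&0\end{pmatrix}\Big\}.
\]
We also allow $(D,*,\varepsilon)$ to be a finite product of rows of the table. By a \emph{factor} of $D$ we then mean one of these rows. Ranks, bases and sets of indices that depend on a rank are always understood factor by factor.

\begin{table}[ht]
\centering
\begin{tabular}{llllll}
\toprule
$D$ & $\varepsilon$ & $G(n)$ & $K(n)$ & $H$ & $H^\sharp$\\
\midrule
$\R$ & $+$ & $Sp(2n,\R)$ & $U(n)$ & $O(p,q)$ & $U(p,q)$\\
$\R$ & $-$ & $O(n,n)$ & $O(n)^2$ & $Sp(2r,\R)$ & $Sp(2r,\R)^2$\\
$\C$, identity & $+$ & $Sp(2n,\C)$ & $Sp(n)$ & $O(r,\C)$ & $O^*(2r)$\\
$\C$, identity & $-$ & $O(2n,\C)$ & $O(2n)$ & $Sp(2r,\C)$ & $Sp(4r,\R)$\\
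$\C$, conjugation & $+$ & $U(n,n)$ & $U(n)^2$ & $U(p,q)$ & $U(p,q)^2$\\
$\HH$, conjugation & $+$ & $O^*(4n)$ & $U(2n)$ & $Sp(p,q)$ & $U(2p,2q)$\\
$\HH$, conjugation & $-$ & $Sp(n,n)$ & $Sp(n)^2$ & $O^*(2r)$ & $O^*(2r)^2$\\
$\R\times\R$ & $+$ & $GL(2n,\R)$ & $O(2n)$ & $GL(r,\R)$ & $Sp(2r,\R)$\\
$\C\times\C$ & $+$ & $GL(2n,\C)$ & $U(2n)$ & $GL(r,\C)$ & $U(r,r)$\\
$\HH\times\HH^{\rm op}$ & $+$ & $GL(2n,\HH)$ & $Sp(2n)$ & $GL(r,\HH)$ & $O^*(4r)$\\
\bottomrule
\end{tabular}
\medskip
\caption{The ten pairs. The last two columns are explained in Sections~\ref{osc} and~\ref{fock}.}\label{table}
\end{table}

The group $G(n)$ contains the elements
\[
m(a)=\begin{pmatrix}a&0\\0&(a^*)^{-1}\end{pmatrix},\quad a\in GL_n(D),\qquad
u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad b^*=\varepsilon b .
\]
We write $SL_n(D)$ for the commutator subgroup of $GL_n(D)$. It is connected and contains the real group $SO(n)$. We regard both as subgroups of $G(n)$ through $m$. For $I\subset\N$, let $G(I)\subset G=\bigcup G(n)$ consist of the elements that involve only the indices in $I$.

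For $n\ge3$, let $\tG(n)$ be the simply connected Lie group whose Lie algebra is the derived algebra of that of $G(n)$. Let $\tG$ be the inductive limit. A representation of $\tG$ is a compatible family of continuous unitary representations of the groups $\tG(n)$. We use the same symbol for a connected subgroup of the derived group of $G(n)$ and for the connected subgroup of $\tG$ that lies over it.

\subsection{Admissible representations}
Fix compact connected semisimple groups $L(n)$, $n\geq3$, with
\[
SO(n)\subset L(n)\subset G(n),\qquad L(n)\subset L(n+1),
\]
and put $L=\bigcup L(n)$. In Olshanski's setting, $L(n)$ is the semisimple part of $K(n)$.

For an infinite set $I\subset\N$, the increasing bijection $\N\to I$ gives a homomorphism $\sigma_I:\tG\to\tG$ with image $\tG(I)$. On each $\tG(n)$ it is conjugation by an even permutation, so it maps $L$ into itself. Let $L_n$ be the image of $L$ for $I=\{n+1,n+2,\dots\}$. These groups decrease with $n$, and $L_n$ commutes with $\tG(n)$.

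\begin{definition}
A representation $(T,\Hs)$ of $\tG$ is \emph{admissible} if $\bigcup_n\Hs^{L_n}$ is dense in $\Hs$.
\end{definition}

Subrepresentations and direct sums of admissible representations are admissible.

\begin{lemma}\label{shift}
Let $T$ be admissible and let $I\subset\N$ be infinite. Then $T\circ\sigma_I$ is admissible and contains a copy of $T$.
\end{lemma}

\begin{proof}
The first claim holds because $\sigma_I(L_n)\subset L_n$. For $\xi\in\Hs^{L_n}$ put $S\xi=T(k)\xi$, where $k\in SO(\infty)$ lies over an even permutation that agrees with $\N\to I$ on $\{1,\dots,n\}$. Two choices of $k$ differ by an element lying over a rotation of the indices $>n$. The preimage of this group of rotations in $Spin(\infty)$ is connected, so that element belongs to $L_n$. Hence $S$ is well defined, and it extends to an isometry of $\Hs$. For $g\in\tG(n)$ we have $T(g)\xi\in\Hs^{L_n}$ and $kgk^{-1}=\sigma_I(g)$. Thus $ST(g)=T(\sigma_I(g))S$.
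\end{proof}

\subsection{The oscillator representation}\label{osc}
Let $V$ be a finitely generated right $D$-module with a nondegenerate sesquilinear form satisfying $(v',v)=\varepsilon(v,v')^*$. There are countably many such spaces up to isometry, and we include $V=0$. The isometry group $H=H_V$ is listed in Table~\ref{table}. For $x\in V^n$, let $\Gr(x)=((x_i,x_j))$ be the Gram matrix.

The real vector space $\WW_n=V^n\oplus V^n=\WW_1^{\oplus n}$ has a symplectic form $[\,\cdot\,,\cdot\,]$ for which $(G(n),H)$ is a reductive dual pair \cite{Ho89}. Translations and modulations define Weyl operators on $L^2(V^n)=L^2(V)^{\otimes n}$, with
\begin{equation}\label{ccr}
\W(w)\W(w')=e^{\frac i2[w,w']}\,\W(w+w'),\qquad w,w'\in\WW_n .
\end{equation}
Since $\tG(n)$ is simply connected and semisimple, it has a unique representation $\omega_n$ on $L^2(V^n)$ with $\omega_n(g)\W(w)\omega_n(g)^{-1}=\W(gw)$. By uniqueness, $\omega_{n+1}$ restricts to $\omega_n\otimes1$. With a suitable scaling of the symplectic form,
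\begin{equation}\label{schrodinger}
\omega_n(m(a))\varphi(x)=\varphi(xa),\qquad \omega_n(u(b))\varphi(x)=e^{i\tr(b\Gr(x))}\varphi(x).
\end{equation}
Here $a\in SL_n(D)$, and $\tr$ is the trace over $\R$. The group $H$ acts by $h\varphi(x)=\varphi(h^{-1}x)$ and commutes with $\omega_n$.

A \emph{Weyl system} for $V$ on a Hilbert space $\Hs$ is a family of unitaries $\W(w)$, $w\in\bigcup\WW_n$, that satisfies \eqref{ccr} and is strongly continuous on each $\WW_n$. By the Stone--von Neumann theorem, $\Hs=L^2(V^n)\otimes\Hs_n$ for every $n$. The operators $\omega_n(g)\otimes1$ define a representation of $\tG$, which we call \emph{attached} to the Weyl system. An intertwiner of Weyl systems also intertwines the attached representations.

Weyl systems can be found inside $G$ itself. Let $I,M\subset\N$ be disjoint finite sets. Let $N(I,M)\subset G(I\cup M)$ be the unipotent group generated by
\begin{itemize}
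\item the $u(b)$ for which the $M\times M$ block of $b$ is zero, and
\item the $m(1+c)$ with $c$ supported on $I\times M$.
\end{itemize}
It is normalized by $G(M)$. Its subgroup $Z(I)=\{u(b):b\text{ supported on }I\times I\}$ commutes with both $N(I,M)$ and $G(M)$.

By \eqref{schrodinger}, the group $N(I,M)$ acts on $L^2(V^I\times V^M)$ without moving the first variable $x\in V^I$. For fixed $x$ it acts by scalar multiples of Weyl operators on $L^2(V^M)$. This defines a $G(M)$-equivariant homomorphism
\begin{equation}\label{px}
p_x:N(I,M)\longrightarrow\{z\W(w):\ |z|=1,\ w\in\WW_M\}.
\end{equation}
The translations that occur are by the vectors $xc$, and the modulations are parametrized in the same way. So every $w$ occurs if $x$ generates $V$. If $x$ is a basis of $V$, then the kernel of $p_x$ is the kernel of the character $u(b)\mapsto e^{i\tr(b\Gr(x))}$ of $Z(I)$.

\subsection{Fock representations}\label{fock}
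Let $J$ be a complex structure on $\WW_1$ that preserves the symplectic form and satisfies $[w,Jw]>0$ for $w\ne0$. There is a unique Gaussian unit vector $\Omega_J\in L^2(V)$ with $\Omega_J(0)>0$ and
\begin{equation}\label{gaussian}
\langle\Omega_J,\W(w)\Omega_J\rangle=e^{-[w,Jw]/4}.
\end{equation}
It depends continuously on $J$, and $h\Omega_J=\Omega_{hJ}$ for $h\in H$. Conversely, if $\psi\in L^2(V)$ is a unit vector and $-\log\langle\psi,\W(w)\psi\rangle$ is a real quadratic form in $w$, then $\psi$ is a multiple of some $\Omega_J$. This is the description of the pure quasi-free states \cite{MV}.

Let $\X_V$ be the set of those $J$ for which $J^{\oplus n}$ commutes with $L(n)$ for all $n$. Since $L(n)$ is connected and semisimple, this says that $L(n)$ fixes $\Omega_J^{\otimes n}$. The set $\X_V$ is a closed $H$-stable subset of the Siegel space of $Sp(\WW_1)$, so $H$ acts properly on it. In Olshanski's setting, $\X_V$ is the symmetric space of the group $H^\sharp$ in Table~\ref{table}, which is the centralizer of $K(n)$ in $Sp(\WW_n)$ \cite{Ho89}. We use this only in Example~\ref{examples}.

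For $J\in\X_V$, form the infinite tensor product
\[
\F_J=\bigotimes_{i\ge1}\big(L^2(V),\Omega_J\big).
\]
It carries a Weyl system. The attached representation is admissible, because $L_n$ fixes the subspace $L^2(V^n)\otimes\Omega_J\otimes\Omega_J\otimes\cdots$. Each $h\in H$ gives a unitary intertwiner $\F_J\to\F_{hJ}$ of representations of $\tG$. The tensor product of two such representations is again of this form, since $\F_J\otimes\F_{J'}=\F_{J\oplus J'}$.

\section{The oscillator bimodule}\label{bimodule}

Fix $V$, and write $\X=\X_V$ and $A=A_V=C_0(\X)\rtimes H$. Put $\s_n=C_c(\X,L^2(V^n))$. We embed $\s_n$ in $\s_{n+1}$ by tensoring $\xi(J)$ with $\Omega_J$, and we set $\s=\bigcup\s_n$. Its elements are sections of the family $(\F_J)$. The group $\tG$ acts on $\s$ pointwise. It commutes with $C_c(\X)$ and with the action $(h\xi)(J)=h\,\xi(h^{-1}J)$ of $H$. Let $(\xi|\eta)\in C_c(\X)$ be the pointwise inner product.

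For a representation $\M$ of $C_0(\X)$, let $\F(\M)$ be the separated completion of $\s\otimes\M$ for the form $\langle u,(\xi|\eta)v\rangle$. If $\M=\int^\oplus\M_J$, then
\[
\F(\M)=\int^\oplus\F_J\otimes\M_J .
\]
This space carries a Weyl system. It is the closure of the increasing union of the subspaces $L^2(V^n)\otimes\M$.

\subsection{The inner product}
For $\xi,\eta\in\s$ and $a\in C_c(H\times\X)$, define
\[
\xi\cdot a=\int_Hh^{-1}\big(a(h)\,\xi\big)\,dh,\qquad \langle\xi,\eta\rangle_A(h)=(\xi|h\eta).
\]
The second formula is \eqref{coefficient}. By properness, $\langle\xi,\eta\rangle_A$ lies in $C_c(H\times\X)$, which gives (A1). A change of variables shows that the form is Hermitian and that $\langle\xi,\eta\cdot a\rangle_A=\langle\xi,\eta\rangle_A*a$. The proof of (A2) is the usual one for proper actions; compare \cite{Ri90}.

\begin{proposition}\label{positive}
We have $\langle\xi,\xi\rangle_A\ge0$ in $A$ for every $\xi\in\s$.
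\end{proposition}

\begin{proof}
Let $\M$ be a representation of $A$. Then $H$ acts diagonally on $\F(\M)$. For $\Phi=\xi\otimes u$ and $\Phi'=\eta\otimes v$ we get Li's integral
\begin{equation}\label{li}
\langle u,\langle\xi,\eta\rangle_A\,v\rangle=\int_H\langle\Phi,h\Phi'\rangle\,dh .
\end{equation}
Choose a cut-off function $\chi$ and put $\widehat\Phi=\int_H\chi\cdot h\Phi\,dh\in\F(\M)$. The integrand has compact support in $h$. We compute
\[
\langle\widehat\Phi,\widehat{\Phi'}\rangle=\int_H\int_H\big\langle\Phi,(h^{-1}\chi)^2\,k\Phi'\big\rangle\,dh\,dk=\int_H\langle\Phi,k\Phi'\rangle\,dk .
\]
So $\langle\xi,\xi\rangle_A$ is a positive operator in every representation of $A$.
\end{proof}

\begin{definition}
The \emph{oscillator bimodule} $\T_V$ is the Hilbert $A$-module obtained by completing $\s$. We write $\Ind_V(\M)=\T_V\otimes_A\M$.
\end{definition}

The group $\tG$ preserves the inner product, so it acts on $\T_V$ by unitary module operators. On sections supported in a fixed compact set, the module norm is at most a constant times the supremum norm. Hence the action of each $\tG(n)$ is strongly continuous, and $\Ind_V(\M)$ is a representation of $\tG$. By the proof above, $\Phi\mapsto\widehat\Phi$ embeds it isometrically and equivariantly in $\F(\M)$. In particular it is admissible.

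\begin{lemma}\label{regular}
For every representation $\M$ of $C_0(\X)$ we have $\Ind_V(R(\M))\simeq\F(\M)$. For $\M=\C_J$, this isomorphism carries right translation by $H_J$ to the action of $H_J$ on $\F_J$.
\end{lemma}

\begin{proof}
For $u\in C_c(H,\M)$, send $\xi\otimes u$ to $\int_Hh^{-1}\xi\otimes u(h)\,dh$. The inner product of two such vectors is
\[
\int_H\int_H\big\langle u(h),\,h^{-1}(\xi|k\eta)\;v(k^{-1}h)\big\rangle\,dh\,dk=\langle u,\langle\xi,\eta\rangle_A\,v\rangle .
\]
So the map is isometric, and it commutes with $\tG$. Letting $u$ concentrate at the identity shows that its range is dense. The last claim follows from the formula for the map.
\end{proof}

\subsection{Fixed vectors and Li's lift}
Let $\M$ be a representation of $A$. Write $P_n$ for the projection onto the $L_n$-fixed vectors. Let $V^n_{\rm reg}$ be the set of $n$-tuples that generate $V$. For $n$ greater than the rank of $V$, this set is open and conull, $H$ acts freely and properly on it, and $SL_n(D)$ acts transitively on it. Let $\theta_n(\M)$ be the Hilbert space of functions
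\[
\Psi:V^n_{\rm reg}\to\M,\qquad \Psi(hx)=h\Psi(x),\qquad \int_{H\backslash V^n_{\rm reg}}\|\Psi(x)\|^2\,dx<\infty .
\]
This is the usual model for the stable range lift of $\M|_H$ \cite{Li1}.

\begin{proposition}\label{level}
For $n$ greater than the rank of $V$, there is a unitary isomorphism $\Ind_V(\M)^{L_n}\simeq\theta_n(\M)$, natural in $\M$. The elements $m(a)$ and $u(b)$ of $\tG(n)$ act on $\theta_n(\M)$ by the formulas \eqref{schrodinger}. For $\nu\in N(\{1,\dots,n\},\{n+1\})$ we have
\begin{equation}\label{compression}
(P_n\nu\Psi)(x)=f_{x,\nu}\,\Psi(x),\qquad f_{x,\nu}(J)=\langle\Omega_J,p_x(\nu)\Omega_J\rangle .
\end{equation}
\end{proposition}

\begin{proof}
Let $e_n:\s\to\s_n$ be the map that pairs every tensor factor beyond the $n$-th with $\Omega_J$. It commutes with $H$ and with functions on $\X$. On $\F(\M)$ it induces the projection onto $L^2(V^n)\otimes\M$, and this subspace is fixed by $L_n$.

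Suppose that $\Phi\in L^2(V^l)\otimes\M$ and $e_n\Phi=0$. Choose even permutations $k_1,k_2,\dots$ that fix $1,\dots,n$ and move $\{n+1,\dots,l\}$ to pairwise disjoint sets. For $i\ne j$ we have $\langle k_i\Phi,k_j\Phi\rangle=\|e_n\Phi\|^2=0$. The vectors $k_i\Phi$ all have the same image under $P_n$, so $P_n\Phi=0$. Hence $P_n=e_n$ on $\F(\M)$. Since $e_n\widehat\Phi=\widehat{e_n\Phi}$, the same holds on $\Ind_V(\M)$. Thus $\Ind_V(\M)^{L_n}$ is the closure of the image of $\s_n\otimes\M$.

View $\Phi\in\s_n\otimes\M$ as an element of $L^2(V^n,\M)$. On vectors supported over a fixed compact subset of $\X$, the form \eqref{li} is bounded by a multiple of the $L^2$-norm. So the $\Phi$ that also have compact support in $V^n_{\rm reg}$ are dense. For these put
\[
\Psi(x)=\int_Hh\,\Phi(h^{-1}x)\,dh .
\]
Unfolding shows that $\|\Psi\|^2$ is given by \eqref{li}. It also shows that $\langle\Psi',\Psi\rangle=\int_{V^n}\langle\Psi'(x),\Phi(x)\rangle\,dx$ for all $\Psi'\in\theta_n(\M)$, so the range is dense. The formulas for $m(a)$, $u(b)$ and $e_n\nu$ hold for $\Phi$ by \eqref{schrodinger} and \eqref{px}. These operators commute with $H$, so the formulas hold for $\Psi$.
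\end{proof}

\section{The commutant}\label{commutant}

We now show that the induced representations have no intertwiners other than the obvious ones.

\begin{theorem}\label{faithful}
Let $\M$ and $\M'$ be representations of $A_V$ and $A_{V'}$. If $V$ and $V'$ are not isometric, there is no nonzero intertwiner $\Ind_V(\M)\to\Ind_{V'}(\M')$. If $V=V'$, induction is a bijection
\[
\Hom_{A_V}(\M,\M')\longrightarrow\Hom_{\tG}\big(\Ind_V(\M),\Ind_V(\M')\big).
\]
\end{theorem}

\begin{proof}
Let $S$ be an intertwiner, and let $n$ exceed the ranks of $V$ and $V'$. Then $S$ commutes with $P_n$, so it restricts to a map $\theta_n(\M)\to\theta_n(\M')$. This map commutes with all $u(b)$, and hence with all bounded Borel functions of $\Gr(x)$.

For $x\in V^n_{\rm reg}$, the surjection $D^n\to V$ defined by $x$ identifies $V$ with the quotient of $(D^n,\Gr(x))$ by its radical. So $\Gr(x)$ determines the isometry class of $V$ and the $H$-orbit of $x$. If $V\not\simeq V'$, the two spectra are disjoint. Then $S$ vanishes on the $L_n$-fixed vectors for all large $n$, and $S=0$.

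Let $V=V'$. Then $S$ is decomposable over $H\backslash V^n_{\rm reg}$. That is,
\[
(S\Psi)(x)=S_x\Psi(x),\qquad S_{hx}=hS_xh^{-1},
\]
for a bounded measurable family of operators $S_x:\M\to\M'$. As $S$ commutes with $m(a)$, we have $S_{xa}=S_x$ for almost all $x$, for each $a\in SL_n(D)$. By transitivity, $S_x$ is almost everywhere equal to a single operator $S_0$. This operator commutes with $H$.

Next, $S$ commutes with the operators \eqref{compression}. So $S_0$ commutes with $f_{x,\nu}$ for almost all $x$, and then for all $x$ by continuity. Fix $x\in V^n_{\rm reg}$. As $\nu$ varies, \eqref{px} and \eqref{gaussian} show that we obtain a nonzero multiple of each function $J\mapsto e^{-[w,Jw]/4}$, $w\in\WW_1$. These functions are real and separate the points of $\X_V$. Hence $S_0$ intertwines the actions of $C_0(\X_V)$, and $S_0\in\Hom_{A_V}(\M,\M')$.

Thus $S$ agrees with $\Ind_V(S_0)$ on the $L_n$-fixed vectors. An operator $S_0$ is determined by its action on $\theta_n(\M)$. This shows both that induction is injective on morphisms and that $S_0$ does not depend on $n$. By admissibility, $S=\Ind_V(S_0)$.
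\end{proof}

\section{Exhaustion}\label{exhaustion}

Let $(T,\Hs)$ be an admissible representation. The commuting operators $T(u(b))$ have a joint spectral measure $E$ on the space of infinite matrices $\beta=(\beta_{ij})_{i,j\in\N}$ over $D$ with $\beta^*=\varepsilon\beta$:
\[
T(u(b))=\int e^{i\tr(b\beta)}\,dE(\beta).
\]
For $a\in SL_n(D)$ and a Borel set $Y$,
\begin{equation}\label{covariance}
T(m(a))\,E(Y)\,T(m(a))^{-1}=E\big(\{\beta:a^*\beta a\in Y\}\big).
\end{equation}
The \emph{rank} of $\beta$ is the supremum of the ranks of its finite blocks. In the last three rows of Table~\ref{table}, $\beta$ amounts to an arbitrary matrix over $\R$, $\C$ or $\HH$, and we mean the rank of that matrix.

We split $\N$ into odd and even indices. The odd indices will supply a Weyl system for the group on the even indices. Lemma~\ref{shift} will then return us to $T$.

\subsection{The rank is finite}
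In this subsection we fix one factor of $D$ and consider only the corresponding component of $\beta$.

\begin{lemma}\label{generic}
The following hold for $E$-almost every $\beta$.
\begin{enumerate}
\item If $\beta$ has finite rank $r$, then its principal block on the first $r$ odd indices is invertible.
\item If $\beta$ has infinite rank, then the rows $y_i=(\beta_{ij})_{j\ \rm odd}$, for $i$ even, are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
For (2) it is enough to show, for each even $k$, that the block formed by the first $k$ even rows and the first $k$ odd columns is invertible. So in both parts we must show that a certain square block is invertible.

For each $\beta$ of the given rank, this block becomes invertible in $a^*\beta a$ for some $n$ and some $a\in SL_n(D)$. In (1), let $a$ move the basis vectors with those $r$ indices to a basis of a complement of the radical. In (2), choose $v_1,\dots,v_k$ with invertible Gram matrix, and independent vectors $v_1',\dots,v_k'$ orthogonal to them. Then move the $2k$ basis vectors involved to the $v_i$ and the $v_i+v_i'$.

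Let $Y_n$ be the set of $\beta$ for which the block is singular, but becomes invertible in $a^*\beta a$ for some $a\in SL_n(D)$. For every $\beta$, the set $\{a\in SL_n(D):a^*\beta a\in Y_n\}$ lies in a proper real analytic subset of a connected group. It therefore has Haar measure zero. By Fubini's theorem and separability, $E(\{\beta:a^*\beta a\in Y_n\})=0$ for almost every $a$. Now \eqref{covariance} gives $E(Y_n)=0$, and we take the union over $n$.
\end{proof}

\begin{proposition}\label{finite}
Almost every $\beta$ has finite rank.
\end{proposition}

\begin{proof}
Suppose not. The spectral projection of the set of matrices of infinite rank commutes with every $T(m(a))$. By admissibility, its range contains a unit vector $\xi$ that is fixed by all rotations of the indices $>n$, for some $n$.

Give $\beta$ the law $\langle\xi,E(\cdot)\xi\rangle$. Consider the rows $y_i$ with $i>n$ even, as vectors in $\R^\N$. By \eqref{covariance}, they satisfy the hypothesis of Theorem~\ref{freedman}; a spare index accounts for the determinant. So, given their empirical covariance $C$, they are independent Gaussian vectors with covariance $C$. By Lemma~\ref{generic} they are linearly independent, so $C$ has infinite rank almost surely.

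The Gram--Schmidt process now gives finitely supported linear functionals $z_1,z_2,\dots$ on $\R^\N$ that are orthonormal for $C$ and depend measurably on $C$. Fix two even indices $i_0,i_1>n$. Given $C$, the $z_k(y_{i_0})$ are independent standard normal variables. Hence the function
\[
q(\beta)=\lim_{N\to\infty}\frac1N\sum_{k\le N}z_k(y_{i_0})^2
\]
equals $1$ almost surely. In other words, $\xi$ lies in the range of $E(\{q=1\})$.

Let $a_t$ be the diagonal matrix with entries $e^t$ and $e^{-t}$ at $i_0$ and $i_1$, and $1$ elsewhere. Replacing $\beta$ by $a_t^*\beta a_t$ changes only two of the rows $y_i$, so it does not change $C$. It multiplies $y_{i_0}$ by $e^t$, and thus multiplies $q$ by $e^{2t}$. By \eqref{covariance}, the vector $T(m(a_t))\xi$ lies in the range of $E(\{q=e^{-2t}\})$. It is therefore orthogonal to $\xi$ for every $t\neq0$. This contradicts the continuity of $T$.
\end{proof}

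\subsection{Construction of a Weyl system}
Let $\sigma=\sigma_I$ for the set $I$ of even indices.

\begin{proposition}\label{weyl}
The representation $T\circ\sigma$ is a direct sum $\bigoplus_VT_V$, where $T_V$ is attached to a Weyl system for $V$.
\end{proposition}

\begin{proof}
Let $\Hs_V$ be the spectral subspace on which the principal block of $\beta$ on all odd indices, taken modulo its radical, is isometric to $V$. By Proposition~\ref{finite}, $\Hs=\bigoplus_V\Hs_V$. Each $\Hs_V$ is invariant under $\sigma(\tG)$, because this group commutes with the $u(b)$ supported on odd indices. Call the resulting representation $T_V$.

Let $r$ be the rank of $V$, and let $I_0$ consist of the first $r$ odd indices. By Lemma~\ref{generic} and Proposition~\ref{finite}, almost every $\beta$ in the spectrum of $\Hs_V$ has rank $r$, and its block $\beta_0$ on $I_0\times I_0$ is isometric to $V$. Choose a basis $x(\beta_0)\in V^{I_0}$ with Gram matrix $\beta_0$, as a Borel function of $\beta_0$.

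Let $M$ run over the initial segments of the even indices. The group $Z(I_0)$ commutes with $N(I_0,M)$ and $\tG(M)$. Moreover $N(I_0,M)$ commutes with the $u(b)$ supported on $I_0\times I_0$, and it preserves $\Hs_V$: it acts on the spectrum, through $m(1+c)$, without changing the isometry class of $\beta$ modulo its radical, and this class equals $V$ exactly on $\Hs_V$. We may therefore disintegrate $\Hs_V$ over $\beta_0$, for all these groups at once.

In the fibre at $\beta_0$, the group $Z(I_0)$ acts by the character given by $\beta_0$. So $N(I_0,M)$ acts through the homomorphism $p_{x(\beta_0)}$ of \eqref{px}. This defines a Weyl system in almost every fibre, and hence a Weyl system $\W$ on $\Hs_V$. By equivariance of \eqref{px}, it satisfies $T_V(g)\W(w)T_V(g)^{-1}=\W(gw)$.

Let $M$ have $n\geq3$ elements, and write $\Hs_V=L^2(V^n)\otimes\Hs_n$. Covariance implies that
\[
T_V(g)=\omega_n(g)\otimes T'(g),\qquad g\in\tG(n),
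\]
for some representation $T'$ of $\tG(n)$. We must show that $T'$ is trivial.

Write $\beta_{0M}$, $\beta_{M0}$ and $\beta_{MM}$ for the other blocks of $\beta$ on $I_0\cup M$. By the definition of $p_x$, the position variable $x'\in V^M$ of the Weyl system is the function of $\beta$ determined by $\beta_{ij}=(x(\beta_0)_i,x'_j)$ for $i\in I_0$ and $j\in M$. Hence $\Gr(x')=\beta_{M0}\beta_0^{-1}\beta_{0M}$. By \eqref{schrodinger},
\[
1\otimes T'(u(b))=\int\exp\Big(i\tr\big(b\,(\beta_{MM}-\beta_{M0}\beta_0^{-1}\beta_{0M})\big)\Big)\,dE(\beta).
\]
The Schur complement in this formula is zero, since $\beta$ and $\beta_0$ have the same rank. So $T'$ is trivial on all $u(b)$. These elements meet every simple factor of the connected semisimple group $\tG(n)$ in a subgroup of positive dimension. Hence they generate it as a normal subgroup, and $T'$ is trivial.
\end{proof}

\subsection{Admissible Weyl systems}

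\begin{proposition}\label{embedding}
Suppose that the representation attached to a Weyl system $(\W,\Hs)$ for $V$ is admissible. Then the Weyl system embeds in $\F(\M)$ for some representation $\M$ of $C_0(\X_V)$.
\end{proposition}

\begin{proof}
Write $\Hs=L^2(V^n)\otimes\Hs_n$. The Weyl operators with indices $>n$ act on $\Hs_n$, and so does $L_n$. Thus $\Hs^{L_n}=L^2(V^n)\otimes\Hs_n^{L_n}$. Let $\eta\in\Hs_n^{L_n}$ be a unit vector. Let $\gamma_m$ be its reduced density operator on the factor $L^2(V)^{\otimes m}$ that belongs to the indices $n+1,\dots,n+m$. The group $L(m)$, shifted to these indices, acts through $\omega_m$ on this factor and fixes $\eta$. Therefore
\begin{equation}\label{trace}
\operatorname{Tr}\big(\gamma_m\,\omega_m(k)\big)=1,\qquad k\in L(m).
\end{equation}

Even permutations belong to $L(m)$ and act by permuting the tensor factors, so they commute with $\gamma_m$. Taking the partial trace of $\gamma_{m+2}$ shows that odd permutations also commute with $\gamma_m$. By Theorem~\ref{definetti}, $\gamma_m=\int\rho^{\otimes m}\,d\mu(\rho)$. The numbers $\operatorname{Tr}(\rho^{\otimes m}\omega_m(k))$ have modulus at most $1$, and by \eqref{trace} their average is $1$. So for almost every $\rho$ they are all equal to $1$; we use here a countable dense set of $k$ and continuity.

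For a $3$-cycle this says that $\operatorname{Tr}\rho^3=1$. Hence $\rho$ is the projection onto a unit vector $\psi$. It then follows that $L(m)$ fixes $\psi^{\otimes m}$ for every $m\geq3$.

Put $f(w)=\langle\psi,\W(w)\psi\rangle$ for $w\in\WW_1$. Invariance under rotations of two indices gives
\[
f(w)f(w')=f(w\cos t+w'\sin t)\,f(-w\sin t+w'\cos t).
\]
Taking $w'=0$ and $t=\pi$ shows that $f$ is even. Since $f(-w)=\overline{f(w)}$, it is real. Taking $w'=0$ and $t=\pi/4$ gives $f(w)=f(w/\sqrt2)^2$. By iteration and continuity at $0$, $f$ is positive. With $t=\pi/4$ and general $w'$, the continuous function $-\log f$ satisfies the parallelogram law, so it is a quadratic form. Thus $\psi$ is a multiple of some $\Omega_J$. As $L(m)$ fixes $\psi^{\otimes m}$, we have $J\in\X_V$.

We may now regard $\mu$ as a measure on $\X_V$. For Weyl operators with indices $>n$, the vector $\eta$ has the same matrix coefficient as the section $J\mapsto\Omega_J\otimes\Omega_J\otimes\cdots$ of the direct integral over $\mu$. Hence the Weyl subsystem of $\Hs$ generated by $L^2(V^n)\otimes\eta$ embeds in $\F(L^2(\mu))$.

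By admissibility, countably many such subsystems span a dense subspace of $\Hs$. The orthogonal projections onto them, scaled by square-summable constants, give an injective intertwiner from $\Hs$ to their direct sum. Its polar part is an isometric embedding. Finally, $\F$ respects direct sums.
\end{proof}

\subsection{The equivalence}

\begin{theorem}\label{main}
Let $G$ be a finite product of groups from Table~\ref{table}, and let $L$ be as in Section~\ref{groups}. The functor
\[
(\M_V)_V\longmapsto\bigoplus_V\Ind_V(\M_V)
\]
is an equivalence from the category of representations of $\bigoplus_VA_V$ to the category of admissible representations of $\tG$.
\end{theorem}

\begin{proof}
The functor is fully faithful by Theorem~\ref{faithful}. Let $T$ be admissible. By Lemma~\ref{shift}, $T\circ\sigma$ is admissible and contains $T$. Propositions~\ref{weyl} and~\ref{embedding}, followed by Lemma~\ref{regular}, give
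\[
T\ \subset\ T\circ\sigma\ =\ \bigoplus_VT_V\ \subset\ \bigoplus_V\F(\M_V)\ \simeq\ \bigoplus_V\Ind_V\big(R(\M_V)\big).
\]
The projection onto $T$ is an intertwiner of the right-hand side. By Theorem~\ref{faithful}, it is induced by projections $Q_V$ on $R(\M_V)$ that commute with $A_V$. Hence $T\simeq\bigoplus_V\Ind_V(Q_VR(\M_V))$.
\end{proof}

\section{Irreducible representations}\label{irred}

\begin{corollary}\label{irreducibles}
For every $J\in\X_V$ and $\lambda\in\widehat{H_J}$, the representation $T_{V,J,\lambda}=\Hom_{H_J}(\lambda,\F_J)$ is nonzero, irreducible and admissible. Every irreducible admissible representation of $\tG$ is of this form. We have $T_{V,J,\lambda}\simeq T_{V',J',\lambda'}$ if and only if some isometry $V\to V'$ carries $(J,\lambda)$ to $(J',\lambda')$. Every admissible representation is of type~I.
\end{corollary}

\begin{proof}
By \eqref{mackey} and Lemma~\ref{regular}, $T_{V,J,\lambda}\simeq\Ind_V(\M_{J,\lambda})$. The functor in Theorem~\ref{main} is an equivalence that respects adjoints, so it preserves commutants. The claims now follow from the facts in Section~\ref{proper}.
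\end{proof}

It remains to compare $\tG$ with the matrix group $G$. A representation of $G$ that is admissible in Olshanski's sense pulls back to an admissible representation of $\tG$, since $L_n$ lies over a subgroup of $K_n$.

\begin{proposition}\label{fullgroup}
Let $T$ be an irreducible unitary representation of $G$ whose pull-back to $\tG$ is admissible. Then the pull-back is one of the $T_{V,J,\lambda}$, and it determines $T$ up to a character of $G$.
\end{proposition}

\begin{proof}
Write the pull-back as $\bigoplus_V\Ind_V(\M_V)$. For $g\in G(n)$ and each $V$, choose a metaplectic operator on $L^2(V^n)$ that implements $g$. It commutes with $H_V$, because the members of a dual pair commute in the metaplectic group. So these operators act on the bimodules $\T_V$, and they define a unitary $T^0(g)$ on the space of $T$. By Theorem~\ref{faithful}, $T^0(g)$ commutes with the commutant of $T(\tG)$. Hence $T^0(g)\in T(\tG)''$.

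The operators $T(g)$ and $T^0(g)$ induce the same automorphism of $T(\tG)$. So $c(g)=T(g)T^0(g)^{-1}$ commutes with $T(\tG)$, and therefore with every $T^0(g')$.

We claim that $c(g)$ also commutes with $c(g')$. Conjugating $g'$ by an even permutation does not change $c(g')$, provided that we conjugate $T^0(g')$ as well. So we may assume that $g$ and $g'$ involve disjoint sets of indices. Then $T(g)$ commutes with $T(g')$, and $T^0(g)$ commutes with $T^0(g')$. The claim follows from
\[
c(g)c(g')=T(g)T(g')\,T^0(g')^{-1}T^0(g)^{-1}.
\]
Thus $c(g)$ commutes with $T(G)$, so it is a scalar. It follows that $T(G)''=T(\tG)''$, and the pull-back is irreducible. By Schur's lemma, two representations of $G$ with the same irreducible pull-back differ by a character.
\end{proof}

\begin{example}\label{examples}
We spell out the parameters for two of the real pairs.

For $(GL(\infty,\R),O(\infty))$, the space $\X_V$ is the Siegel upper half space of degree $r$, and $H=GL(r,\R)$ acts by $Z\mapsto hZh^t$. Every orbit contains a point $i+s$ with $s$ real and diagonal, unique up to the order of the entries. So an irreducible admissible representation of $\tG$ is given by finitely many distinct real numbers $s_j$, multiplicities $k_j\geq1$, and an irreducible representation of $\prod_jO(k_j)$.

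For $(Sp(2\infty,\R),U(\infty))$, we have $H=O(p,q)$ and $\X_V=U(p,q)/(U(p)\times U(q))$. By Mostow's decomposition, the $H$-orbits and their stabilizers are those of $O(p)\times O(q)$ on real $p\times q$ matrices. So an irreducible admissible representation of $\tG$ is given by integers $p_0,q_0\geq0$, finitely many distinct positive singular values $s_j$ with multiplicities $k_j$, and an irreducible representation of $O(p_0)\times O(q_0)\times\prod_jO(k_j)$.
\end{example}

\end{document}
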